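# Anosov and positive representations of geometric origin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth projective families over complete curves whose monodromy, on a summand of the cohomology, is Anosov and Zariski dense in a simple Lie group of arbitrarily large real rank. Examples exist in each of the five series of classical groups allowed by Hodge theory, and their monodromy groups are thin closed surface groups. We also show that the middle convolution of an odd symmetric power, of degree at least five, of a uniformizing local system on a punctured sphere is Θ-positive. This gives Zariski dense Θ-positive representations of geometric origin in $\mathrm{SO}(p,q)$ whenever $p\ge3$, $q\ge4p^2$ and $p+q$ is odd.

**Contents.** 1. Introduction · 2. Background on convolution and twisted cycles · 3. Parallel transport along geodesics · 4. Existence of Anosov monodromy over complete curves · 5. Positive representations and middle convolution

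## 1. Introduction

The monodromy group of a family of smooth projective varieties lies in the group of integer points of its Zariski closure. Griffiths and Schmid [GS] asked whether it has finite index there. In many familiar families it does. When it does not, the group is called *thin* [Sa], and usually little is known about its structure.

The first thin examples are due to Deligne–Mostow [DM] and Nori [No]. Fuchs, Meiri and Sarnak [FMS] found thin hypergeometric groups of unbounded dimension in the rank one groups $\mathrm O(n,1)$. In simple groups of higher rank, ping-pong arguments give examples in $\mathrm{Sp}(4)$ [BT] and $\mathrm{Sp}(6)$ [BDN, RTTW].

Filip [Fi] showed that the examples of [BT] have a much stronger property: they satisfy a cusped version of Labourie's Anosov condition [La]. Anosov representations of surface groups are faithful, are quasi-isometric embeddings, and have limit curves in flag manifolds. Filip's theorem concerns Hodge numbers $(1,1,1,1)$, and hence real rank two. The Anosov property has since been proved for families of Higgs bundles of higher rank [BDL], but that method provides neither an integral structure nor a family of varieties.

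This leaves open whether Zariski dense Anosov monodromy occurs in algebraic geometry in large real rank, and in particular over a complete base. We show that it does.

**Theorem 4.1.** *Fix one of the series*
$$\mathrm{SO}(p,q),\qquad \mathrm{SU}(p,q),\qquad \mathrm{Sp}(p,q),\qquad \mathrm{Sp}(2k,\mathbb R),\qquad \mathrm{SO}^*(2k)$$
*and an integer $r\ge2$. There are a smooth projective curve $B$, a smooth projective morphism $f:\mathcal Z\to B$, and a direct summand of some $R^if_*\mathbb Q$, whose monodromy $\rho$ has the following properties.*

1. *The representation $\rho$ is Anosov, and in particular faithful.*
2. *Its real Zariski closure is locally isomorphic to a simple group in the given series, of real rank at least $r$.*
3. *Its image is a thin closed surface group.*

**Remark.** The remaining classical series are $\mathrm{SL}(k,\mathbb R)$, $\mathrm{SL}(k,\mathbb H)$ and the complex groups. Their members of large rank are not of Hodge type, so they cannot occur [Si, §4].

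Among Anosov representations, the Θ-positive ones of Guichard and Wienhard [GW, GLW] form higher Teichmüller spaces. For $\mathrm{SO}(p,q)$ the corresponding components of the character variety were constructed in [Co, ABC+], and positivity was shown to be a closed condition in [BP]. Our second result produces positive representations by Katz's middle convolution $\mathrm{MC}_{-1}$ [Ka1].

**Theorem 5.1.** *Let $p\geq 3$ and $X=\mathbb P^1\setminus D$, where $D$ is finite, $\infty\in D$ and $|D|\ge3$. Let $V_1$ be any lift to $\mathrm{SL}(2,\mathbb R)$ of the uniformizing local system of $X$. Then $\mathrm{MC}_{-1}(\mathrm{Sym}^{2p-1}V_1)$ underlies a real variation of Hodge structure of weight $2p$ with Hodge numbers $(h,1,\dots,1,h)$. Its monodromy is a Θ-positive representation into $\mathrm O(p,q)$, with $q=p-1+2h$, whose Zariski closure contains $\mathrm{SO}(p,q)$.*

**Corollary 5.7.** *Let $p\ge3$ and $q\ge4p^2$, with $p+q$ odd. There is a local system of geometric origin on a punctured sphere, defined over $\mathbb Z$, whose monodromy is a Zariski dense Θ-positive representation into $\mathrm{SO}(p,q)$. This representation is faithful and has thin image.*

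**Remark.** For odd $p$ the parity condition is necessary, again by [Si]. The Hodge numbers $(h,1,\dots,1,h)$ are those of the irreducible $\mathbb C^*$-fixed points in the exotic components of [ABC+, §4.2]. Those components concern closed surfaces, whereas our positive examples need a puncture. We do not decide whether the components for closed surfaces contain Zariski dense points of geometric origin.

Both theorems come from one construction. We twist a symmetric power of the uniformizing local system by a finite local system ramified at a moving point, and take cohomology. This is a form of the constructions of Kodaira–Parshin [Pa], Long–Moody [Lo] and Katz. We compute with arcs carrying twisted coefficients, as is done for braid groups in [Bi]. Zariski closures of monodromy groups of such families of twists are studied in [Ka2]. Our main concern is the discrete group itself.

As the point moves along a geodesic, it drags a trail behind it. The coefficient on the trail grows at the rate given by the symmetric power, and is corrected whenever the geodesic crosses its own past. If the systole is large, the corrections come from the distant past and are negligible. This proves the Anosov property.

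On a punctured surface, arcs from the moving point to the cusps define isotropic flags. For an ideal quadrilateral, their intersection numbers are derivatives of the kernel $|t-t'|^{2p-1}$. Lowering the exponent to $2p-2$ deforms these flags, without loss of transversality, to osculating flags of a Veronese curve. Positivity then follows by gluing along a triangulation, as in Fock–Goncharov [FG].

## 2. Background on convolution and twisted cycles

In this section we fix terminology and describe the local systems used in both theorems.

### 2.1. General definitions

A local system on a smooth curve is *of geometric origin* if, on a dense Zariski open set, it is a direct summand of $R^if_*\mathbb C$ for a smooth projective morphism $f$. Such a local system is semisimple, and the Zariski closure of its monodromy has semisimple identity component [De, §4.2].

Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. A linear representation $\rho$ of a closed surface group is *$n$-Anosov* if there are $c,\epsilon>0$ with
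$$\sigma_n(\rho(g))/\sigma_{n+1}(\rho(g))\ge c\,e^{\epsilon|g|}$$
for all $g$, where $|g|$ is word length. By [KLP, BPS] this is equivalent to the dynamical definition.

### 2.2. The convolution

Let $\Gamma\subset\mathrm{SL}(2,\mathbb R)$ be a torsion-free lattice and $X=\Gamma\backslash\mathbb H^2$. Let $V_1$ be the tautological rank two local system, and put $V=\mathrm{Sym}^mV_1$ with $m\ge1$. We give $V$ its $\mathrm{SL}(2,\mathbb R)$-homogeneous metric. Along a unit speed geodesic, $V$ is an orthogonal sum of flat lines whose flat sections have norms proportional to $e^{(m/2-j)t}$, $0\le j\le m$. Write $V^+$ for the line with $j=0$ and $V^-$ for the sum of the others.

Let $\pi:B\to X$ be a connected finite étale cover, with graph $\Delta\subset B\times X$. Let $\mathcal U$ be a unitary local system of rank $n$ on $(B\times X)\setminus\Delta$. We assume that it has finite monodromy and that its monodromy around $\Delta$ is a scalar $\lambda\ne1$. For $b\in B$ and $x=\pi(b)$, let $U_b$ be its restriction to $\{b\}\times(X\setminus x)$. Put
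$$M_b=V\otimes U_b,\qquad H_b=\operatorname{im}\big(H_1(X\setminus x;M_b)\to H_1^{BM}(X\setminus x;M_b)\big),$$
where $BM$ denotes Borel–Moore homology. By Poincaré duality, $H_b$ is also the image of $H^1_c$ in $H^1$. These spaces form a local system $H$ on $B$. The intersection pairing identifies $H^*$ with the local system obtained in the same way from $M^*\cong V\otimes\mathcal U^*$.

If $X$ is closed of genus $g$, then $\lambda\neq1$ gives
$$H_b=H_1^{BM}(X\setminus x;M_b),\qquad \dim H_b=(m+1)n(2g-1).\tag{2.1}$$

### 2.3. Intersection numbers

We represent classes by finite sums of arcs carrying piecewise flat coefficients. Arcs may end at $x$ or at a cusp, and the boundary must vanish elsewhere.

Let $z$ and $y$ be cycles in general position, with coefficients $w$ in $M_b$ and $\phi$ in $M_b^*$. To compute $\langle z,y\rangle$, make $y$ compact by truncating each end and attaching a small circle. This shows that $\langle z,y\rangle$ is the sum of the following terms.

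* **(I1)** Each crossing contributes $\pm\phi(w)$.
* **(I2)** Each pair of ends at $x$, oriented away from $x$, contributes $\varepsilon\,\phi(w)/(1-\lambda)$. Here $\phi$ is transported counterclockwise around $x$ to the end of $z$, and $\varepsilon$ is a universal sign.
* **(I3)** Suppose that each coefficient of $y$ at a cusp has the form $\phi=(\mathsf t-1)\phi'$, where $\mathsf t$ is the local monodromy. Then each pair of ends at that cusp contributes $\pm\phi'(w)$, with $\phi'$ transported around the cusp.

### 2.4. Parallel transport

**Lemma 2.1.** *Suppose that $X$ is closed. Let $\alpha$ be an embedded arc from $x$ to $x'$, lifted to a path from $b$ to $b'$.*

1. *The local system $\mathcal U$ identifies $M_b$ and $M_{b'}$ over $X\setminus\alpha$, by a map of the form $\mathrm{id}_V\otimes(\text{isometry})$. The parallel transport of $c\in H_b$ is the unique class in $H_{b'}$ with the same restriction to $X\setminus\alpha$.*
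2. *Let $z$ represent $c$, miss $x'$, and meet $\alpha$ in finitely many points. Regard $z$ as a chain with coefficients in $M_{b'}$. Then the transport of $c$ is represented by $z+\alpha\otimes S$, where $S$ is the piecewise flat section along $\alpha$ whose initial value and jumps cancel $\partial z$.*

*Proof.* Let $b_t$ be the lifted path and $x_t=\pi(b_t)$. The set $\{b_t\}\times(X\setminus\alpha)$ never meets $\Delta$, which gives the identification. Each inclusion $X\setminus\alpha\subset X\setminus x_t$ is a homotopy equivalence. Restriction therefore trivializes $H$ along the path, proving (1).

In (2), the boundary of $z$ in $M_{b'}$ is supported on finitely many points of $\alpha\setminus x'$. There is no boundary condition at $x'$, so $S$ exists. The resulting cycle agrees with $z$ off $\alpha$, and (1) applies. ∎

## 3. Parallel transport along geodesics

In this section $X$ is closed, with systole $\ell$. We prove the following.

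**Theorem 3.1.** *There is $\ell_0=\ell_0(m,\lambda)$ such that the monodromy of $H$ is $n$-Anosov whenever $\ell\ge\ell_0$.*

Fix a continuous Hermitian norm on $H$. Constants $K,K_i$ depend only on $m$ and $\lambda$. Constants $C,C_0$ may depend on all the data, but not on the geodesic considered. We assume $\ell>2$. Then geodesic arcs of length at most one are embedded, and two such arcs in general position meet at most once. Put
$$\delta=\sum_{d\in\mathbb Z,\ d\ge\ell-1}e^{-d/6},$$
which tends to zero as $\ell\to\infty$.

### 3.1. Polygonal chains

A *polygonal chain* $z$ is a finite sum of geodesic arcs of length at most one with piecewise flat coefficients. Its *mass* $\mu(z)$ is the sum, over its arcs, of the supremum of the norm of the coefficient.

There is a constant $C_0$ with the following properties, for all $b$ and for both $M_b$ and $M_b^*$.

* **(a)** Every polygonal cycle satisfies $\|[z]\|\le C_0\mu(z)$.
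* **(b)** There is a linear choice of polygonal representatives $c\mapsto z_c$ with $\mu(z_c)\le C_0\|c\|$.
* **(c)** Any point of $X\setminus x$ can be joined to $x$ by a polygonal path on which the flat coefficient with initial value $w$ has mass at most $C_0|w|$.

For (a), integrate compactly supported closed forms representing a basis of $H_b^*$. For (b), use a fine geodesic triangulation with a vertex at $x$. Both choices can be made locally uniformly in $b$, and $B$ is compact. Property (c) holds because $X$ has finite diameter. By moving vertices slightly, the chains in (b) and (c) can be put in general position with respect to any finite collection of arcs and points, apart from their prescribed endpoints.

Choose an integer $R\ge1$ with $C_0e^{-mR/2}\le\delta$.

### 3.2. The trail of the moving point

Let $\gamma:\mathbb R\to X$ be a unit speed geodesic, lifted to $B$, and let $L\ge1$ be an integer. Write $x_k=\gamma(k)$, let $b_k$ be its lift, and put $\gamma_k=\gamma|_{[k-1,k]}$. We estimate the singular values of the parallel transport $P:H_{b_0}\to H_{b_L}$.

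By continuity it suffices to treat a dense set of geodesics. We may thus assume that $\gamma$ is not periodic, and that no $x_k$ with $-R\le k\le L+R$ is a multiple point of $\gamma|_{[-R,L+R]}$. A geodesic loop has length at least $\ell$. Hence, apart from common endpoints of consecutive arcs,
$$\gamma_j\text{ meets }\gamma_k\text{ only if }|k-j|\ge\ell-1.\tag{3.1}$$

Consider a cycle at $b_0$ of the form
$$z_0=\sum_{-R<j\le0}\gamma_j\otimes S+z'.\tag{3.2}$$
Here $S$ is a flat section of $V^+\otimes U_{b_0}$ on $[-R,0)$, with limit $v$ at $0$, and we allow $v=0$. The chain $z'$ is polygonal, in general position, and misses $x_1,\dots,x_{L+R}$. Put $\mu=\mu(z')$.

Apply Lemma 2.1 to $\gamma_1,\dots,\gamma_L$ in turn. Step $k$ adds the arc $\gamma_k$, with a coefficient that we again call $S$. It changes the coefficients on older arcs only by piecewise flat isometries. We obtain a cycle $z_L$ representing $P[z_0]$, which depends linearly on the coefficients of $z_0$.

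Let $w_j=\sup_{\gamma_j}|S|$. The end of $\gamma_{k-1}$ supplies the initial value of $S$ on $\gamma_k$. Every other arc meeting $\gamma_k$ causes one jump, of norm at most twice the supremum of its coefficient. We count the ends of $z'$ at $x_0$ as jumps at time $0$. By (3.1), the sum $J_k$ of the norms of the jumps on $[k-1,k)$ satisfies
$$J_k\le2\mu+2\sum_{j\le k-\ell+1}w_j.\tag{3.3}$$
Decompose $S=S^++S^-$ according to $V=V^+\oplus V^-$. The identifications of Lemma 2.1 respect this decomposition.

**Lemma 3.2.** *Let $\kappa\in\{\frac m2-\frac13,\frac m2-\frac16\}$ and $A=\max_{-R<j\le L}e^{-\kappa j}w_j$. Then $A\ge|v|$ and*
$$A\le e^{-\kappa L}|S^+(L)|+K_1(\mu+\delta A).$$

*Proof.* For $j\le0$ we have $w_j=e^{mj/2}|v|$, so the maximum over these $j$ equals $|v|$. Since $\kappa\ge\frac16$, inequality (3.3) gives
$$J_k\le2(\mu+\delta A)e^{\kappa k}.$$
Between jumps, $|S^+|$ grows exactly like $e^{mt/2}$, and $|S^-|$ grows at most like $e^{(m/2-1)t}$. Solve for $S^-$ forwards from its initial value $0$, and for $S^+$ backwards from time $L$. For $1\le k\le L$ and $t\in[k-1,k]$ this gives
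$$|S^-(t)|\le e^m\sum_{1\le i\le k}e^{(m/2-1)(k-i)}J_i,$$
$$|S^+(t)|\le e^{-m(L-k)/2}|S^+(L)|+e^m\sum_{k\le i\le L}e^{-m(i-k)/2}J_i.$$
The second bound also holds for $|v|$, with $k=0$ and $J_0=0$. Multiply by $e^{-\kappa k}$ and insert the bound for $J_i$. The two resulting geometric series have ratios at most $e^{-2/3}$ and $e^{-1/6}$, which proves the lemma. ∎

From now on $\ell$ is so large that $K_1\delta\le\frac14$.

### 3.3. Proof of Theorem 3.1

**Lemma 3.3.** *We have $\sigma_{n+1}(P)\le Ce^{(m/2-1/3)L}$.*

*Proof.* Take $\kappa=\frac m2-\frac13$, $v=0$ and $z'=z_c$ in (3.2). The linear condition $S^+(L)=0$ defines a subspace of $H_{b_0}$ of codimension at most $n$. On this subspace Lemma 3.2 gives $A\le2K_1\mu\le C\|c\|$. Thus $\mu(z_L)\le Ce^{\kappa L}\|c\|$, and the claim follows from (a). ∎

**Lemma 3.4.** *If $\ell$ is large enough in terms of $m$ and $\lambda$, then $\sigma_n(P)\ge C^{-1}e^{(m/2-1/6)L}$.*

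*Proof.* Take $\kappa=\frac m2-\frac16$ and $v\ne0$. Close up the chain along $\gamma|_{[-R,0]}$ by a path $z'$ between $x_{-R}$ and $x_0$, as in (c), using the same path for all $v$. The choice of $R$ gives $\mu\le\delta|v|\le\delta A$. Lemma 3.2 now yields
$$|S^+(L)|\ge\tfrac12Ae^{\kappa L}.\tag{3.4}$$
We also have $\mu(z_L)\le KAe^{\kappa L}$.

To see that this large coefficient survives in homology, we pair $z_L$ with a cycle
$$y=\sum_{L<i\le L+R}\gamma_i\otimes\phi+y'$$
with coefficients in $M_{b_L}^*$. Here $\phi$ is flat, vanishes on $V^-\otimes U_{b_L}$, and has norm $e^{-m(t-L)/2}$. We choose it so that, after the transport in (I2), $\phi(S(L))=|S^+(L)|$. The path $y'$ joins $x_{L+R}$ to $x_L$ as in (c), so $\mu(y')\le\delta$. By (a), $\|[y]\|\le C$.

By (I2) and (3.4), the ends of $\gamma_L$ and $\gamma_{L+1}$ contribute to $\langle z_L,y\rangle$ a term of modulus at least $\frac14Ae^{\kappa L}$. By (3.1), the crossings of $z_L$ with the arcs $\gamma_i$, $i>L$, contribute at most
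$$\sum_{i>L}e^{-m(i-1-L)/2}\big(\delta Ae^{\kappa i}+\mu\big)\le K\delta Ae^{\kappa L}.$$
The terms involving $y'$, including its end at $x_L$, contribute at most $K\mu(y')\mu(z_L)$, which has a bound of the same form. Hence
$$|\langle z_L,y\rangle|\ge(\tfrac14-K_2\delta)Ae^{\kappa L}.$$
If $K_2\delta\le\frac18$, then $\|P[z_0]\|\ge C^{-1}e^{\kappa L}|v|$. In particular the linear map $v\mapsto[z_0]$ is injective, so its image has dimension $n$. Since $\|[z_0]\|\le C|v|$, the lemma follows. ∎

The two lemmas give $\sigma_n(P)/\sigma_{n+1}(P)\ge C^{-1}e^{L/6}$. By compactness this extends to non-integer lengths, with another constant. Every element of $\pi_1(B)$ is represented by a based geodesic loop of length comparable to its word length. This proves Theorem 3.1. ∎

## 4. Existence of Anosov monodromy over complete curves

In this section we prove the first theorem of the introduction.

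**Theorem 4.1.** *Each of the series $\mathrm{SO}(p,q)$, $\mathrm{SU}(p,q)$, $\mathrm{Sp}(p,q)$, $\mathrm{Sp}(2k,\mathbb R)$, $\mathrm{SO}^*(2k)$ contains simple groups of arbitrarily large real rank that occur, up to local isomorphism, as the real Zariski closure of an Anosov monodromy representation. This representation is a direct summand of the rational cohomology of a smooth projective family over a smooth projective curve, and its image is a thin closed surface group.*

Throughout the section, $m$ is odd or $m=2$.

### 4.1. Defining the families

Let $\Gamma$ be a torsion-free subgroup of finite index in the norm one group of a maximal order in an indefinite quaternion division algebra over $\mathbb Q$. Then $X$ is closed. It carries a projective family of abelian surfaces $\mathcal A\to X$ whose first real cohomology is $V_1\oplus V_1$. By residual finiteness, the systole and the genus $g$ of $X$ can be taken as large as we wish. We assume $g\ge3$.

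Let $Q$ be the dihedral group of order $8$, the quaternion group of order $8$, or the Heisenberg group of order $27$. Let $U$ be a faithful irreducible complex representation of $Q$, of dimension $n=2$, $2$ or $3$ respectively. In each case $Q$ has two generators whose commutator generates the centre. Send the first pair of standard generators of $\pi_1(X\setminus x)$ to these, and the others to $1$. We obtain a surjection $\psi:\pi_1(X\setminus x)\to Q$ under which the loop around $x$ acts on $U$ by a scalar $\lambda\ne1$.

We now apply the Kodaira–Parshin construction. The normalizer of $\ker\psi$ in the fundamental group of $X\times X$ minus the diagonal has finite index. Its quotient by $\ker\psi$ is an extension of a closed surface group by $Q$, and such an extension becomes a direct product over a subgroup of finite index. So $\psi$ extends to $\pi_1((B\times X)\setminus\Delta)$ for some finite étale cover $B\to X$. The extension defines $\mathcal U$. It also defines a $Q$-cover $\mathcal Y\to B\times X$ branched along $\Delta$, which is smooth and projective over $B$. Put
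$$f:\mathcal Z=\mathcal Y\times_X\mathcal A^m\longrightarrow B,$$
where $\mathcal A^m$ is the $m$-fold fibre power over $X$. This morphism is smooth and projective.

**Lemma 4.2.** *The local system $H$ is a direct summand of $R^{m+1}f_*\mathbb C$. Every conjugate of $H$ under $\mathrm{Aut}(\mathbb C)$ is isomorphic to $H$ or $\overline H$.*

*Proof.* The centre of $Q$ has no invariants in $U$, so $H_b=(H^1(\mathcal Y_b;V)\otimes U)^Q$. By the Künneth formula, $V$ is a summand of the $m$-th cohomology of $\mathcal A^m\to X$. The Leray spectral sequence therefore exhibits $H$ as a subquotient of $R^{m+1}f_*\mathbb C$, and semisimplicity makes it a summand. For the second claim, $V$ is irreducible with rational traces, and every conjugate of $U$ is $U$ or $\overline U$. ∎

Fix $b\in B$ and write $H$ and $M$ also for $H_b$ and $M_b$. Let $\mathfrak g$ be the Lie algebra of the real Zariski closure of the monodromy. It is semisimple by Lemma 4.2. It preserves the nondegenerate Hermitian form given by the intersection pairing, so its complexification $\mathfrak g_{\mathbb C}$ embeds in $\mathfrak{gl}(H)$.

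### 4.2. Pushing along simple loops

Present $X$ as a $4g$-gon with boundary word $e_1\cdots e_{2g}e_1^{-1}\cdots e_{2g}^{-1}$ and all vertices at $x$. Triangulate it by the diagonals from the initial vertex. In $H_1(X;\mathbb Z/2)$, the sides of the triangles span the planes
$$\langle e_1+\dots+e_{j-1},\,e_j\rangle\quad(2\le j\le2g),\qquad\langle e_j,\,e_{j+1}+\dots+e_{2g}\rangle\quad(1\le j<2g).$$
These planes are pairwise distinct.

Each edge $a$ is an essential simple loop. Let $M(a)$ be the space of flat sections of $M$ on $a\setminus x$, and define $M(T)$ similarly for a triangle $T$. Let $H_a\subset H$ be the image of $M(a)$, and let $H_T$ be the sum of the $H_a$ over the sides of $T$. The spaces $H_a$ span $H$. If $a_1,a_2,a_3$ are the sides of $T$ with the boundary orientation, then
$$[a_1\otimes w]+[a_2\otimes w]+[a_3\otimes w]=0\qquad\text{for }w\in M(T).\tag{4.1}$$

**Lemma 4.3.** *Each map $M(a)\to H_a$ is an isomorphism, and $H_T$ is the direct sum of the spaces of any two sides of $T$. If $T$ and $T'$ are the triangles adjacent to $a$, then $H_T\cap H_{T'}=H_a$.*

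*Proof.* Take at most three edges that are independent in $H_1(X;\mathbb Z/2)$. Their complement $\Sigma$ is connected, and its first homology has image of dimension at least $2g-3\ge3$. Thus $\pi_1(\Sigma)$ has noncyclic image in $\Gamma$, and this image is Zariski dense in $\mathrm{SL}_2$. Since $U$ has finite monodromy, $H_2^{BM}(\Sigma;M)=H^0(\Sigma;M)=0$. The long exact sequence in Borel–Moore homology shows that the direct sum of the corresponding spaces $M(a)$ injects into $H$. The lemma follows from this, relation (4.1), and the distinctness of the planes. ∎

Let $V_a'$ be the sum of the eigenlines of the holonomy of $V$ along $a$ whose eigenvalues have modulus different from $1$. Let $H_a'\subset H_a$ correspond to $V_a'\otimes U$.

**Lemma 4.4.** *For each edge $a$ there is $\tau_a\in\mathfrak g$, diagonalizable with real eigenvalues, whose image is $H'_a$. Its nonzero eigenvalues are the nonzero numbers $m-2j$, $0\le j\le m$. Moreover, $H_T=H'_{a_1}+H'_{a_2}+H'_{a_3}$ for every triangle $T$.*

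*Proof.* Choose $k>0$ so that $a^k$ lifts to a loop in $B$ along which $\mathcal U$ has trivial monodromy over $X\setminus a$. Let $P_a$ be the monodromy of $H$ along this loop. Restriction to $X\setminus a$ is unchanged by the transport and has kernel $H_a$. So $P_a$ acts trivially on $H/H_a$.

By Lemma 2.1(1), a class in $H_a$ remains represented by a flat section on $a\setminus x_t$ as $x_t$ moves along $a$. Evaluate this section at a point just behind $x_t$. This shows that $P_a$ acts on $H_a$ as the holonomy of $V$ along $a^k$, tensored with a unitary map. Take $\tau_a$ to be the suitably rescaled logarithm of the hyperbolic part of $P_a$ in its real Jordan decomposition. It lies in $\mathfrak g$ and has the stated image and eigenvalues.

If $m$ is odd, then $H_a'=H_a$ and the last assertion is clear. Let $m=2$, and identify $V$ and $V^*$ over $T$ with $\mathfrak{sl}_2$. The sides of $T$ have holonomies $g_1,g_2,g_3\in\Gamma$ with $g_3g_2g_1=1$. The annihilator of $V'_{a_i}$ is spanned by the trace-free part $g_i^0$ of $g_i$. The elements $g_1,g_2$ generate a noncyclic, hence irreducible, subgroup of $\Gamma$. Therefore $1,g_1,g_2,g_2g_1$ span the $2\times2$ matrices, and $g_1^0,g_2^0,g_3^0$ are independent.

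By (4.1), a functional on $H_T$ is a triple in $M(T)^*$ with sum zero. If it kills every $H'_{a_i}$, its $i$-th entry lies in $g_i^0\otimes U^*$. It is therefore zero. ∎

**Proposition 4.5.** *An endomorphism of $H$ commuting with every $\tau_a$ is scalar. If $Q$ is the Heisenberg group, then $H$ and $H^*$ are not isomorphic as $\mathfrak g$-modules.*

*Proof.* Let $(\widetilde H,\widetilde M)$ be $(H,M)$ or $(H^*,M^*)$. The preceding lemmas apply to both pairs, with the same elements $\tau_a$. Let $\Phi:H\to\widetilde H$ intertwine all the $\tau_a$. Then $\Phi$ maps $H_a'$ into $\widetilde H_a'$. By Lemma 4.4 it maps $H_T$ into $\widetilde H_T$, and by Lemma 4.3 it maps $H_a$ into $\widetilde H_a$. So it induces maps $\Phi_a:M(a)\to\widetilde M(a)$.

By Lemma 4.3, the relations (4.1) are the only relations among the sides of $T$. Applying $\Phi$ to them shows that the three maps $\Phi_{a_i}$ are restrictions of a single map $M(T)\to\widetilde M(T)$. These maps glue to a flat homomorphism $M\to\widetilde M$ on $X\setminus x$, which induces $\Phi$.

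The local system $V$ is irreducible under $\ker\psi$, and $U$ is irreducible under $Q$. Hence every flat endomorphism of $M$ is scalar. In the Heisenberg case $\lambda\ne\lambda^{-1}$, so every flat homomorphism $M\to M^*$ vanishes. ∎

### 4.3. Elements of small rank

The next lemma is a weak form of results of Zarhin [Za]. We include a proof.

**Lemma 4.6.** *For each $d$ there is $N_0$ with the following property. Let $N\ge N_0$, and let $\mathfrak s\subset\mathfrak{gl}(N,\mathbb C)$ be a semisimple complex subalgebra. Suppose that $\mathfrak s$ contains a set of semisimple elements of rank at most $d$ whose commutant consists of the scalars. Then $\mathfrak s$ is $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$.*

*Proof.* The representation is irreducible. It is thus a tensor product of representations of the simple ideals $\mathfrak s_i$, of dimensions $N_1\ge N_2\ge\cdots$. A semisimple element with nonzero component in $\mathfrak s_i$ has rank at least $N/N_i$, which is at least $\sqrt N$ for $i\ge2$. If $N>d^2$, all the given elements therefore lie in $\mathfrak s_1$. The hypothesis on the commutant then forces $\mathfrak s=\mathfrak s_1$.

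The elements of rank at most $d$ form a nonzero closed invariant cone, which must contain a long root vector. The associated coroot $h$ then satisfies $\operatorname{tr}h^2\le2d^3$. Let $l$ be the rank of $\mathfrak s$, let $\varpi$ be the highest weight, and let $2\varrho$ be the sum of the positive roots. With long roots of square length $2$, the Casimir formula reads
$$\operatorname{tr}h^2=2N(\varpi,\varpi+2\varrho)/\dim\mathfrak s.$$
Each simple root occurs in at least $l$ positive roots, so $(\varpi,2\varrho)\ge l/3$. Also $\dim\mathfrak s\le4l^2$. Hence $N\le12d^3l$.

For large $N$ it follows that $l$ is large, that $\mathfrak s$ is classical, and that $N<l^2/2$. In large rank, the only nontrivial irreducible representations of dimension below $l^2/2$ are the standard one and its dual. ∎

### 4.4. Proof of Theorem 4.1

Fix $m$ and $Q$. Choose $X$ so that Theorem 3.1 applies, and so that $N=\dim H$, given by (2.1), is at least the constant $N_0$ for $d=(m+1)n$. Then $H$ is $n$-Anosov. By Lemmas 4.4 and 4.6 and Proposition 4.5, $\mathfrak g_{\mathbb C}$ is $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$.

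The local system $V$ is real and has an invariant $(-1)^m$-symmetric form. The representation $U$ is real and orthogonal in the dihedral case, and quaternionic and symplectic in the quaternion case. Passing from $M$ to $H$ preserves the real or quaternionic structure and reverses the symmetry of the form. In the Heisenberg case, Proposition 4.5 gives $\mathfrak g_{\mathbb C}=\mathfrak{sl}_N$. This determines $\mathfrak g$:

| $Q$ | $m$ odd | $m=2$ |
|---|---|---|
| dihedral | $\mathfrak{so}(p,q)$ | $\mathfrak{sp}(N,\mathbb R)$ |
| quaternion | $\mathfrak{sp}(p,q)$ | $\mathfrak{so}^*(N)$ |
| Heisenberg | $\mathfrak{su}(p,q)$ | $\mathfrak{su}(p,q)$ |

For odd $m$, the element $\tau_a$ has $(m+1)/2$ distinct positive eigenvalues. So the real rank $\min(p,q)$ is at least $(m+1)/2$. The real ranks of $\mathfrak{sp}(N,\mathbb R)$ and $\mathfrak{so}^*(N)$ are $N/2$ and $\lfloor N/4\rfloor$, which tend to infinity with $g$. Thus the real rank is unbounded in each series.

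By Lemma 4.2, the sum of the isotypic components of $H$ and $\overline H$ in $R^{m+1}f_*\mathbb C$ is defined over $\mathbb Q$. This is the required summand. It has the same real Zariski closure as $H$. It is Anosov because its singular values are those of $H$, each repeated the same number of times.

Finally, the integer points of its Zariski closure form a lattice, by the theorem of Borel and Harish-Chandra. In real rank at least two this lattice has property (T). It therefore has no surface subgroup of finite index, and the monodromy is thin. ∎

## 5. Positive representations and middle convolution

In this section $p\ge3$, $m=2p-1$ and $X=\mathbb P^1\setminus D$, where $\infty\in D$ and $s=|D|\ge3$. The group $\Gamma$ is any lift of the Fuchsian group of $X$. We take $B=X$, and let $\mathcal U$ be the real rank one local system of $\sqrt{t-x}$. Then $\lambda=-1$, and $H$ is by definition the middle convolution $\mathrm{MC}_{-1}(V)$. The symplectic form $\omega$ of $V$ gives $H$ a nondegenerate symmetric form. Let $\rho$ be the monodromy of $H$.

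**Theorem 5.1.** *The local system $H$ underlies a real variation of Hodge structure of weight $2p$ with Hodge numbers $(h,1,\dots,1,h)$. The representation $\rho:\Gamma\to\mathrm O(p,q)$, where $q=p-1+2h$, is Θ-positive, and its Zariski closure contains $\mathrm{SO}(p,q)$.*

### 5.1. Hodge numbers

At each point of $D$, the monodromy of $M_x$ is a single Jordan block with eigenvalue $\pm1$. Let $s_+$ be the number of points where the eigenvalue is $1$. The Euler characteristic formula gives
$$N=\dim H_x=2p(s-1)-s_+.\tag{5.1}$$

**Lemma 5.2.** *The Hodge numbers of $H$ are $(h,1,\dots,1,h)$, where $N=2h+2p-1$. After a choice of sign, the form on $H$ has $p$ positive and $q=p-1+2h\ge3p-3$ negative directions.*

*Proof.* The local system $M_x$ underlies a polarized real variation of weight $m$ with quasi-unipotent local monodromy. Let $\mathcal E^0,\dots,\mathcal E^m$ be its Hodge line bundles, extended to $\mathbb P^1$ by Deligne's extension.

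We use Zucker's theory ([Zu]; see [DS] for middle convolutions). It shows that $H$ is a variation of weight $m+1$, polarized by the intersection form, and that $H_x$ is a sub-Hodge structure of $H^1(X\setminus x;M_x)$. The quotient is a Tate twist of the local coinvariants. Here it has type $(m+1,m+1)$, since there is a single Jordan block at each point of $D$. Finally, $\mathrm{Gr}_F^jH^1(X\setminus x;M_x)$ is the first hypercohomology of
$$\theta:\mathcal E^j\longrightarrow\mathcal E^{j-1}\otimes\Omega^1(\log(D+x)).$$

Let $1\le j\le m$. Since $V_1$ is uniformizing, $\theta$ is an isomorphism on $X\setminus x$. It is also an isomorphism along $D$, where the period map is a logarithm. Near $x$, the twist by $U_x$ only tensors the extended Hodge bundles by a common line bundle. So there $\theta$ is an isomorphism onto $\mathcal E^{j-1}\otimes\Omega^1$. Its cokernel in the logarithmic complex has length one, and hence $h^{j,m+1-j}=1$.

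The Hodge–Riemann relations give one sign on the $p$ summands with $j$ odd, and the opposite sign on the rest. The bound on $q$ follows from (5.1), since $s_+\le s$ and $s\ge3$. ∎

### 5.2. Positive configurations

We recall what we need from [GW] and [GLW, §§2–3]. For $q>p$, let $\mathcal F$ be the space of flags of isotropic subspaces of dimensions $1,\dots,p-1$ in $\mathbb R^{p,q}$. Two flags are *transverse* if their subspaces of equal dimension pair nondegenerately. Fix transverse flags $f^\pm$. Let $\mathsf U$ be the unipotent radical of the stabilizer of $f^+$ in $\mathrm O(p,q)$. Let $\mathsf L\cong(\mathbb R^*)^{p-1}\times\mathrm O(1,q-p+1)$ be the stabilizer of both flags. There is a semigroup $\mathsf N\subset\mathsf U$ with the following properties.

* **(P1)** The sets $\mathsf Nf^-$ and $\mathsf N^{-1}f^-$ are connected components of the set of flags transverse to both $f^+$ and $f^-$. The identity component of $\mathsf L$ normalizes $\mathsf N$.
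* **(P2)** The map $(w_i)\mapsto\prod\exp w_i$ is a bijection from a product of cones onto $\mathsf N$. Each cone is a half-line in a simple root space, or the open future cone in the last simple summand $\mathbb R^{1,q-p+1}$. The order of the factors can be chosen independently of $q$.
* **(P3)** A $k$-tuple is *positive* if it lies in the $\mathrm O(p,q)$-orbit of some $(f^+,u_1\cdots u_{k-2}f^-,\dots,u_1f^-,f^-)$ with $u_i\in\mathsf N$. Positivity is invariant under dihedral permutations and passes to subtuples.
* **(P4)** Osculating flags at cyclically ordered points of the Veronese curve in $\mathrm{Sym}^{2p-2}\mathbb R^2=\mathbb R^{p,p-1}\subset\mathbb R^{p,q}$ form a positive tuple.

Property (P4) holds because Lusztig's semigroup for $\mathrm{SO}(p,p-1)$ maps into $\mathsf N$; see [Co, §7] and [ABC+, §7.2]. By (P3), the positive quadruples are the translates of $(f^+,uf^-,f^-,v^{-1}f^-)$ with $u,v\in\mathsf N$.

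A representation of $\Gamma$ is *Θ-positive* if there is an equivariant map from a nonempty $\Gamma$-invariant subset of $\partial\mathbb H^2$ to $\mathcal F$ that sends cyclically ordered tuples to positive tuples. We will use the set of cusps.

**Lemma 5.3.**

1. *Positivity is locally constant on the space of pairwise transverse quadruples.*
2. *If $q'\ge q$, a quadruple in $\mathbb R^{p,q}$ that is positive in $\mathbb R^{p,q'}$ is positive in $\mathbb R^{p,q}$.*
3. *If $(f_1,\dots,f_k)$ and $(f_1,f_j,f_k,f)$ are positive, with $1<j<k$, then $(f_1,\dots,f_k,f)$ is positive.*

*Proof.* For (1), move the first and third flags to $f^\pm$ by a locally continuous choice of isometry, and apply (P1).

For (2), use primes for the larger group. The involution fixing $\mathbb R^{p,q}$ and negating its complement acts on the cones in (P2). Its fixed sets are the cones of the smaller group, so $\mathsf N'\cap\mathsf U=\mathsf N$. Normalize the quadruple to $(f^+,uf^-,f^-,v^{-1}f^-)$ with $u,v\in\mathsf U$. Some element of $\mathsf L'$ conjugates $u$ and $v$ into $\mathsf N'$. Since $\mathsf L$ meets every component of $\mathsf L'$, this element can be taken in $\mathsf L$.

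For (3), put $(f_1,\dots,f_k)$ in the form (P3). There is $l\in\mathsf L$ with $lf_j\in\mathsf Nf^-$ and $lf\in\mathsf N^{-1}f^-$. As $f_j\in\mathsf Nf^-$, property (P1) shows that $l$ normalizes $\mathsf N$. So $f=v^{-1}f^-$ with $v\in\mathsf N$. Translation by $v$ puts the enlarged tuple in the form (P3). ∎

### 5.3. A family of kernels

Fix real numbers $t_1<t_2<t_3<t_4$. Let $E$ be the space of distributions with basis
$$d_{i,a}:\varphi\mapsto\varphi^{(a)}(t_i),\qquad 1\le i\le4,\quad 0\le a\le p-2.$$
For $\nu\in[2p-2,2p-1]$ define a symmetric form on $E$ by
$$\beta_\nu(d_{i,a},d_{j,b})=(-1)^{p-1}\,\partial_t^a\partial_{t'}^b|t-t'|^\nu\Big|_{(t,t')=(t_i,t_j)}.$$
This vanishes for $i=j$, since $a+b<\nu$. These kernels give the classical invariant forms of finite index on principal series representations of $\mathrm{SL}(2,\mathbb R)$; see [DP].

A *realization* of $\beta_\nu$ is a linear map $\iota:E\to\mathbb R^{p,q}$ that pulls the form back to $\beta_\nu$. It defines four chains of isotropic subspaces $\langle\iota d_{i,a}:a<k\rangle$, $1\le k\le p-1$.

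**Lemma 5.4.** *The form $\beta_{2p-1}$ is negative definite on a subspace of dimension $3p-4$. Every realization of $\beta_{2p-1}$ in $\mathbb R^{p,q}$, $q>p$, defines a positive quadruple of flags.*

*Proof.* Let $E_0\subset E$ be the annihilator of the polynomials of degree less than $p$. It has codimension $p$ and dimension $3p-4$. For $2p-2<\nu<2p$ there is $c_\nu>0$ with
$$(-1)^p|u|^\nu=c_\nu\int_0^\infty\Big(\cos u\zeta-\sum_{k<p}\frac{(-1)^k(u\zeta)^{2k}}{(2k)!}\Big)\frac{d\zeta}{\zeta^{1+\nu}}.$$
This follows by scaling, because the Taylor remainder has sign $(-1)^p$. The formula can be differentiated $2p-4$ times under the integral. Put $u=t-t'$. Every monomial in the subtracted polynomial has degree less than $p$ in $t$ or in $t'$. So for nonzero $d\in E_0$,
$$\beta_\nu(d,d)=-c_\nu\int_0^\infty|d(e^{i\zeta t})|^2\frac{d\zeta}{\zeta^{1+\nu}}<0.$$
This proves the first assertion. By continuity, $\beta_{2p-2}$ is negative semidefinite on $E_0$.

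By Lemma 5.3(2) we may now assume $q\ge4p-4$. We proceed in three steps.

*Step 1: every realization of $\beta_\nu$ gives pairwise transverse flags.* Write $\nu^{\underline a}=\nu(\nu-1)\cdots(\nu-a+1)$. From $\nu^{\underline{a+b}}=\nu^{\underline a}(\nu-a)^{\underline b}$ and the Vandermonde determinant we get, for $i\ne j$,
$$\det\big(\beta_\nu(d_{i,a},d_{j,b})\big)_{a,b<k}=\pm|t_i-t_j|^{k(\nu-k+1)}\prod_{a<k}a!\,\nu^{\underline a}.$$
This is nonzero for $k\le p-1$.

*Step 2: positivity depends only on $\nu$.* Split the image of a realization into its radical and a nondegenerate complement. Scale the radical component to zero. This is a path of realizations, so positivity is unchanged by Step 1 and Lemma 5.3(1). Two realizations with nondegenerate image differ by an element of $\mathrm O(p,q)$, by Witt's theorem.

*Step 3: there is a continuous family of realizations.* Choose a complement $E_1$ of $E_0$ and a Euclidean norm on $E_0$. Let $R_\nu$ be the nonnegative square root of $-\beta_\nu|_{E_0}$. Give $E_0\oplus E_1\oplus E_1^*$ the quadratic form $(d_0,d_1,\phi)\mapsto-|d_0|^2+\phi(d_1)$, which has signature $(p,4p-4)$. Then
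$$d_0+d_1\longmapsto\big(R_\nu d_0,\ d_1,\ \beta_\nu(2d_0+d_1,\cdot)|_{E_1}\big)$$
realizes $\beta_\nu$ and is continuous in $\nu$.

It thus suffices to find one positive realization of $\beta_{2p-2}$. Let $e_1,e_2$ be the standard basis of $\mathbb R^2$. The invariant form of signature $(p,p-1)$ on $\mathrm{Sym}^{2p-2}\mathbb R^2$ can be normalized to pair $(te_1+e_2)^{2p-2}$ with $(t'e_1+e_2)^{2p-2}$ to $(-1)^{p-1}(t-t')^{2p-2}$. So the derivatives of the Veronese curve at the $t_i$ realize $\beta_{2p-2}$, and (P4) applies. ∎

### 5.4. The boundary map

**Proposition 5.5.** *The representation $\rho$ is Θ-positive.*

*Proof.* Identify the space of flat sections of $H$ on $\mathbb H^2$ with $\mathbb R^{p,q}$. For a cusp $c$, let $F^k(c)\subset\mathrm{Sym}^m\mathbb R^2$ be the unique $k$-dimensional subspace invariant under its stabilizer. The subspace $F^p(c)$ is Lagrangian. For a finite cusp $c=t$, the space $F^k(c)$ is spanned by the derivatives of order less than $k$ of $v_t=(te_1+e_2)^m$. We normalize $\omega(v_t,v_{t'})=(t-t')^m$.

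Let $\Omega_c$ be the set of $\tilde x\in\mathbb H^2$ for which the geodesic ray from $\tilde x$ to $c$ projects injectively to $X$. Write $\alpha$ for the projected ray and $x$ for its initial point. Choose a unit flat section of $U_x$ along $\alpha$, which is unique up to sign. Each $w\in F^{p-1}(c)$ then gives a cycle $\alpha\otimes w$.

If $\mathsf t$ is the local monodromy of $M_x$ at the cusp, then
$$w=(\mathsf t-1)w'\quad\text{for some }w'\in F^p(c).\tag{5.2}$$
Thus the cycle can be made compact, and its class lies in $H_x$. We obtain a map $\iota_c:F^{p-1}(c)\to\mathbb R^{p,q}$, defined up to sign.

This map does not depend on $\tilde x\in\Omega_c$. Indeed, the cycle changes by an isotopy when $\tilde x$ slides along its ray, or moves within a small horoball at $c$. Any two points of $\Omega_c$ are joined by such moves. Therefore $\xi(c)=(\iota_cF^k(c))_{1\le k\le p-1}$ is well defined and $\rho$-equivariant.

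Choose a geodesic ideal triangulation of $X$ in which every edge borders two different triangles, for instance by straightening the double of a triangulated $s$-gon. Lift it to $\mathbb H^2$. Consider two adjacent triangles, and choose the coordinate so that their vertices are $t_1<t_2<t_3<t_4$. Take $\tilde x$ on their common edge. The four rays from $\tilde x$ project to embedded arcs $\alpha_1,\dots,\alpha_4$ that meet only at $x$.

We compute the pairings by §2.3, using a parallel copy of $\alpha_i$ when $i=j$. There are no crossings. The terms at the cusps vanish by (5.2), because $F^p$ is Lagrangian. Trivialize $U_x$ near $x$ with a cut between $\alpha_4$ and $\alpha_1$. Counterclockwise transport from $\alpha_j$ to $\alpha_i$ crosses the cut exactly when $i<j$. So (I2) gives
$$\langle\alpha_i\otimes w,\alpha_j\otimes w'\rangle=\pm\tfrac12\operatorname{sign}(i-j)\,\omega(w,w'),$$
with one overall sign. Since $m$ is odd, the map $d_{i,a}\mapsto\iota_{t_i}(\partial_t^av_t|_{t_i})$ pulls the form back to $\pm\frac12\beta_{2p-1}$.

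The minus sign would give a positive definite subspace of $\mathbb R^{p,q}$ of dimension $3p-4>p$. So the sign is plus. By Lemma 5.4, the $\xi(t_i)$ are flags and form a positive quadruple.

Any finite set of cusps lies among the vertices of an ideal polygon made of triangles of the triangulation. Build this polygon one triangle at a time. Lemma 5.3(3) shows that $\xi$ is positive on its vertices. ∎

### 5.5. The Zariski closure

We use two facts about middle convolution from [Ka1, Chapters 2 and 6] and [DR].

* Since $V$ is irreducible of rank at least two, $H_{\mathbb C}$ is irreducible.
* Let $P_c$ be the monodromy of $H$ around a point $c\in D\setminus\infty$. If $V$ has eigenvalue $1$ at $c$, then $P_c$ is the sum of an identity matrix and a Jordan block of size $2p-1$ with eigenvalue $-1$. If $V$ has eigenvalue $-1$, then $P_c$ is the sum of an identity matrix and a unipotent Jordan block of size $2p+1$.

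**Proposition 5.6.** *The Zariski closure of $\rho(\Gamma)$ contains $\mathrm{SO}(p,q)$.*

*Proof.* Let $G$ be the identity component of the complex Zariski closure, and $\mathfrak s$ its Lie algebra. The elements $P_c$ generate $\rho(\Gamma)$ and permute the $G$-isotypic components of $H_{\mathbb C}$. Each $P_c^2$ is unipotent, so it lies in $G$. If $P_c$ exchanged two components, it would be conjugate to $-P_c$ on their sum. Its Jordan form excludes this. So there is one isotypic component. Since $P_c^2$ has just one nontrivial Jordan block, $G$ acts irreducibly, and $\mathfrak s$ is semisimple.

Complete $\log P_c^2$ to an $\mathfrak{sl}_2$ in $\mathfrak s$. Under this subalgebra, $H_{\mathbb C}$ is an orthogonal sum $Y\oplus W$, where $Y$ is irreducible of dimension $2p\mp1$ and $W$ is trivial. If $\dim Y=2p+1$, then $s_+\le s-1$. In both cases (5.1) gives $\dim W\ge2p-3\ge3$. We have
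$$\mathfrak{so}(H_{\mathbb C})=\Lambda^2Y\oplus(Y\otimes W)\oplus\Lambda^2W,$$
where $\Lambda^2Y$ is multiplicity free and has no trivial summand.

The $Y$-isotypic part of $\mathfrak s$ is therefore $Y\otimes W''$, for a subspace $W''\subset\mathbb C^\epsilon\oplus W$ with $\epsilon\le1$. Its trivial part lies in $\Lambda^2W$, and all other parts lie in $\Lambda^2Y$. Let $W'$ be the projection of $W''$ to $W$. The trivial part preserves $W'$, so $Y\oplus W'$ is $\mathfrak s$-invariant. Hence $W'=W$.

It follows that $W''\cap W$ has codimension at most one in $W$. It therefore contains a non-isotropic vector $w$. Brackets of $Y\otimes w$ with itself span $\Lambda^2Y$, so $\Lambda^2Y\subset\mathfrak s$. Then $Y\otimes W\subset\mathfrak s$, and this subspace generates $\mathfrak{so}(H_{\mathbb C})$. ∎

Lemma 5.2 and Propositions 5.5 and 5.6 prove Theorem 5.1.

### 5.6. Examples of geometric origin

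**Corollary 5.7.** *Let $p\ge3$ and $q\ge4p^2$, with $p+q$ odd. There is a local system of geometric origin on a punctured sphere, defined over $\mathbb Z$, whose monodromy is a Zariski dense Θ-positive representation into $\mathrm{SO}(p,q)$. This representation is faithful and has thin image.*

*Proof.* Let $D$ consist of $0$, $\infty$ and the $(s-2)$-th roots of unity. Let $\Pi(t)$ be a squarefree polynomial with roots in $D$. The Legendre family is uniformizing on $\mathbb P^1\setminus\{0,1,\infty\}$, and $t\mapsto t^{s-2}$ is étale over this curve. So the first cohomology of
$$y^2=\Pi(t)\,u(u-1)(u-t^{s-2})$$
is a lift $V_1$ of the uniformizing local system of $X$, defined over $\mathbb Z$. Thus $H$ is also defined over $\mathbb Z$.

As $m$ is odd, $M_x$ is the $m$-th symmetric power of the first cohomology of the twisted family
$$y^2=(t-x)\,\Pi(t)\,u(u-1)(u-t^{s-2}).$$
Hence $H_x$ is a subquotient, pure of weight $m+1$, of the $(m+1)$-st cohomology of the $m$-fold fibre power of this family over $X\setminus x$. Compactify these varieties smoothly for $x$ in a dense open set. The cohomology of the compactification surjects onto the weight $m+1$ part, so $H$ is of geometric origin.

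Lemma 5.2 shows that $N$ is odd, so $s_+$ is odd. Varying $\Pi$ changes the sign of the local monodromy at an arbitrary even subset of $D$. Therefore every odd $s_+\le s$ occurs. Taking all $s\ge2p-1$ in (5.1), we obtain every odd $N>2p(2p-3)$, and in particular $N=p+q$.

Replace $\rho$ by $\rho\otimes\det\rho$. This takes values in $\mathrm{SO}(p,q)$, is still integral and of geometric origin, and acts in the same way on flags. By Theorem 5.1 it is Θ-positive and Zariski dense. It is faithful because $\xi$ is injective and $\Gamma$ acts faithfully on its cusps. Its image is a nonabelian free group, while the ambient arithmetic group has property (T). So the image is thin. ∎

**Remark 5.8.** The case $s=3$ uses only quadratic twists of the Legendre family. It gives such representations of the free group of rank two in $\mathrm{SO}(p,3p-3)$ and $\mathrm{SO}(p,3p-1)$, for every $p\ge3$.

## References

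[ABC+] M. Aparicio-Arroyo, S. Bradlow, B. Collier, O. García-Prada, P. Gothen, A. Oliveira, *SO(p,q)-Higgs bundles and higher Teichmüller components*, Invent. Math. 218 (2019).

[BDN] J. Bajpai, D. Dona, M. Nitsche, *Thin monodromy in Sp(4) and Sp(6)*, arXiv:2112.12111.

[BP] J. Beyrer, B. Pozzetti, *Positive surface group representations in PO(p,q)*, arXiv:2106.14725.

[Bi] S. Bigelow, *Braid groups are linear*, J. Amer. Math. Soc. 14 (2001).

[BPS] J. Bochi, R. Potrie, A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[BT] C. Brav, H. Thomas, *Thin monodromy in Sp(4)*, Compos. Math. 150 (2014).

[BDL] S. Bronstein, C. Davalo, Q. Li, *Anosov representations from cyclic Higgs bundles*, arXiv:2611.14302.

[Co] B. Collier, *SO(n,n+1)-surface group representations and Higgs bundles*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

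[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

[DP] T. Delzant, P. Py, *Kähler groups, real hyperbolic spaces and the Cremona group*, Compos. Math. 148 (2012).

[DR] M. Dettweiler, S. Reiter, *An algorithm of Katz and its application to the inverse Galois problem*, J. Symbolic Comput. 30 (2000).

[DS] M. Dettweiler, C. Sabbah, *Hodge theory of the middle convolution*, Publ. RIMS 49 (2013).

[Fi] S. Filip, *Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents*, arXiv:2110.07533.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[FMS] E. Fuchs, C. Meiri, P. Sarnak, *Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions*, J. Eur. Math. Soc. 16 (2014).

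[GS] P. Griffiths, W. Schmid, *Recent developments in Hodge theory*, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975.

[GLW] O. Guichard, F. Labourie, A. Wienhard, *Positivity and representations of surface groups*, arXiv:2106.14584.

[GW] O. Guichard, A. Wienhard, *Generalizing Lusztig's total positivity*, Invent. Math. 239 (2025).

[KLP] M. Kapovich, B. Leeb, J. Porti, *A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings*, Geom. Topol. 22 (2018).

[Ka1] N. Katz, *Rigid Local Systems*, Ann. of Math. Stud. 139, 1996.

[Ka2] N. Katz, *Twisted L-Functions and Monodromy*, Ann. of Math. Stud. 150, 2002.

[La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[Lo] D. D. Long, *Constructing representations of braid groups*, Comm. Anal. Geom. 2 (1994).

[No] M. Nori, *A nonarithmetic monodromy group*, C. R. Acad. Sci. Paris 302 (1986).

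[Pa] A. N. Parshin, *Algebraic curves over function fields I*, Izv. Akad. Nauk SSSR 32 (1968).

[RTTW] J. M. Riestenberg, D. Taha, S. Trettel, A. Wienhard, *Resolving thinness of degree-six symplectic hypergeometric monodromy groups*, arXiv:2605.25935.

[Sa] P. Sarnak, *Notes on thin matrix groups*, in Thin Groups and Superstrong Approximation, MSRI Publ. 61, 2014.

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[Za] Yu. G. Zarhin, *Linear simple Lie algebras and ranks of operators*, in The Grothendieck Festschrift III, Birkhäuser, 1990.

[Zu] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. 109 (1979).
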